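\documentclass[aps,pre,onecolumn,notitlepage]{revtex4-1}
\usepackage{amsmath,amssymb}
\def\e{\mathrm{e}}
\def\Re{\mathop{\rm Re}\nolimits}
\def\Im{\mathop{\rm Im}\nolimits}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\long\def\paragraph#1{\par\medskip\textbf{#1.}}
\long\def\statement#1#2{\par\smallskip\noindent\textbf{#1.} {\itshape #2}\par\smallskip}
\def\qed{\hfill$\square$\par\smallskip}

\begin{document}
\title{Uniform bounds and uniform asymptotics for Riemann problems in self-focusing media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The evolution of a jump between two plane waves under the focusing nonlinear Schr\"odinger
equation is studied through estimates that are uniform in space, in time and in the data.
It is proved that the amplitude never exceeds an absolute constant times the larger initial
amplitude, whatever the dispersion and the jumps in amplitude, wavenumber and phase.
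It is also proved that, in the semiclassical limit, the solution is close to a (possibly
degenerate) finite-gap solution near every point of the space-time plane. No transition zones,
critical parameters or discrete spectra are excluded. For a jump of fixed size, the spectral curve
is a uniquely characterized self-similar solution of the Whitham equations, of genus at most three.
\end{abstract}
\maketitle

\paragraph{Introduction}
A jump between two uniform states of a self-focusing medium opens into an expanding region of rapid
oscillations. For the focusing nonlinear Schr\"odinger (NLS) equation, Biondini \cite{B2018}
classified the resulting patterns using numerics and the self-similar Whitham solution of
\cite{EGKK} (see also \cite{Bikbaev}). The focusing Whitham equations are elliptic, and that work
left open both the justification of the classification and the description of colliding flows.

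Rigorous results have come from the inverse scattering transform (IST) and nonlinear steepest
descent. They cover the one-sided step \cite{BKS}, equal backgrounds \cite{BM}, outward flows
\cite{BLS1} and certain sectors for inward flows \cite{BV,BLS2}; the IST itself is developed in
\cite{BLS1,BLM}. The most complete picture is due to Boutet de Monvel, Lenells and Shepelsky
\cite{BLS1,BLS2}. Assuming no discrete spectrum, they found five scenarios for colliding waves of
equal amplitude, some with genus-3 sectors. These estimates hold on compact subsets of each sector,
and each boundary needs its own analysis. This has been done for the soliton edge of a one-sided
step \cite{KM}, for the outer edge with equal backgrounds \cite{ZGW}, and, under a spectral
assumption, in a narrow zone between two genus-3 sectors \cite{BLS3}.

As a result, to our knowledge it was not even known whether the solution of a general Riemann
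problem stays bounded, although global existence has recently been obtained for several classes of
non-decaying data \cite{Ath,KWXZ}. The mass is infinite and the energy is not coercive. Nor do the
backgrounds control the amplitude, since a plane wave of amplitude $A$ carries rogue waves of height
$(2n+1)A$ for every $n$ \cite{AAS}.

Here we prove an amplitude bound valid for all Riemann problems at once, and a finite-gap description
valid on the whole line. Both follow from one observation: a suitably corrected Wronskian of the Lax
eigenfunctions, taken with respect to the spectral parameter, behaves like a rational function of
bounded degree for all $x$ and $t$.

\paragraph{The NLS equation and its finite-gap solutions}
The equation is
\be
i\epsilon q_t+\epsilon^2q_{xx}+2|q|^2q=0 .
\label{nls}
\ee
For $\epsilon=1$ it is the compatibility condition of $\Psi_x=U\Psi$ and $\Psi_t=V\Psi$, where
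\be
U=\begin{pmatrix}-ik&q\\-\bar q&ik\end{pmatrix},\qquad
V=2kU+i\begin{pmatrix}|q|^2&q_x\\ \bar q_x&-|q|^2\end{pmatrix}.
\label{lax}
\ee
We call a solution \emph{finite-gap} if there is a traceless matrix $L(k;x,t)$, rational in $k$ and
anti-Hermitian for real $k$, with
\be
L_x=[U,L],\qquad L_t=[V,L],\qquad L=-4ik\sigma_3+O(1)\quad(k\to\infty).
\label{fg}
\ee
Its spectral curve is $w^2=\det L(k)$. If $L$ has $p$ poles, clearing the denominator gives a
polynomial matrix of degree $p+1$, so the genus is at most $p$. When the determinant of that
polynomial has simple zeros, one obtains the usual theta-function solutions \cite{BBEIM}. Multiple
zeros also allow their degenerations, such as solitons or breathers on a background of lower genus.

\paragraph{Riemann problems for the focusing NLS equation}
We take the initial conditions (IC) of \cite{B2018},
\be
q(x,0)=c_\pm\e^{-2iB_\pm x/\epsilon}\quad(\pm x>0),\qquad
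c_\pm=A_\pm\e^{\pm i\phi/\epsilon},\quad B_\pm=\pm\mu/2,
\label{ic}
\ee
with $A_\pm\ge0$ and $A=\max(A_-,A_+)>0$. Let $q_\pm(x,t)$ be the plane waves generated by the two
halves. We say that the IC \emph{has a jump} if $q_+\not\equiv q_-$.

\statement{Theorem 1}{There is an absolute constant $C_0$ such that, for all $\epsilon>0$, $A_\pm$,
$\mu$ and $\phi$, the problem \eqref{nls}, \eqref{ic} has a global solution, smooth for $t>0$, with
\be
|q(x,t)|\le C_0\max(A_-,A_+)\qquad\text{for all }x\in\mathbb R,\ t>0 .
\label{bound}
\ee
It is the only bounded solution for which $\|q-q_\pm\|_{L^2(\mathbb R_\pm)}$ is locally bounded in time.}

The substitution $q\mapsto Aq(Ax/\epsilon,A^2t/\epsilon)$ reduces everything to $\epsilon=A=1$, which
we assume from now on. It turns the semiclassical limit into the limit $t\to\infty$. Put
\be
U_\pm=\begin{pmatrix}-i(k-B_\pm)&c_\pm\\-\bar c_\pm&i(k-B_\pm)\end{pmatrix},\qquad
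\lambda_\pm^2=(k-B_\pm)^2+A_\pm^2,\qquad P=\lambda_+^2\lambda_-^2\det[U_+,U_-].
\ee
If the IC has a jump, $P$ is a nonzero polynomial of degree at most six. Its zero set $S$ consists of
$E_\pm=B_\pm+iA_\pm$, their conjugates, and at most one more pair $\kappa,\bar\kappa$. For $k\notin S$
the four eigenlines of $U_+$ and $U_-$ are distinct.

Given $\xi\in\mathbb R$, call a rational function $Q$ \emph{admissible} if
$\lambda_+^2\lambda_-^2Q$ is a polynomial and there is a continuous $u\ge0$ on $\mathbb C$, with
$u(\bar k)=u(k)$ and $u=0$ on $\mathbb R$, such that:
\begin{enumerate}
\item[(i)] Away from the zeros and poles of $Q$, locally $u=|\Im g|$ with $(g')^2=Q$. Near infinity,
$g=2k^2+\xi k+O(1/k)$.
\item[(ii)] In the upper half plane, $\{u>0\}$ has exactly two components $D_+$ and $D_-$. They contain
the far parts of the rays $\arg k=\pi/4$ and $\arg k=3\pi/4$, respectively.
\item[(iii)] The branch $\lambda_\pm\sim k$ continues to a single-valued analytic function in $D_\pm$,
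with opposite boundary values on every arc that has $D_\pm$ on both sides.
\end{enumerate}

\statement{Theorem 2}{Take any sequence of ICs with convergent parameters $(c_\pm,\mu)$, and any points
$(x_n,t_n)$ with $t_n\to\infty$ and $x_n/t_n\to\xi\in[-\infty,\infty]$. Then a subsequence of the
translated solutions $q_n(x_n+\cdot,t_n+\cdot)$ converges locally uniformly to a solution $\tilde q$.
If $\xi=\pm\infty$, then $\tilde q$ is the limiting wave $q_\pm$ up to a constant phase. If $\xi$ is finite:

(a) $\tilde q$ is finite-gap, and its matrix $L$ has at most six poles.

(b) Suppose that the limiting IC has a jump. Then it has exactly one admissible function $Q_\xi$,
which is independent of $\phi$, and $\det L=Q_\xi$. The matrix $PL$ is a polynomial, and $L$ is regular
wherever $u>0$. The curve $w^2=Q_\xi(k)$ has genus at most three.}

Since the sequences are arbitrary, Theorem 2 is a uniform statement. In the original variables, for
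every $\eta,\mu_0>0$ there is $T_0$ with the following property. If $|\mu|\le\mu_0A$ and
$A^2t/\epsilon\ge T_0$, then for \emph{every} $x$ the solution is within $\eta A$ of a finite-gap
solution on the window $|x'-x|\le\epsilon/(\eta A)$, $|t'-t|\le\epsilon/(\eta A^2)$. The time $T_0$
does not depend on $A_\pm$ or $\phi$, so arbitrarily weak jumps are included.

In the proofs we may assume that each IC has a jump.

\paragraph{The Riemann--Hilbert problem}
Write $a\wedge b$ for the determinant of two vectors, $\zeta^*(k)=\overline{\zeta(\bar k)}$, and a prime
for $d/dk$. Set
\[
\theta=kx+2k^2t,\quad k_0=-\frac{x}{4t},\quad y=|\Im k|,\quad \delta=\min_\pm|k-B_\pm|,\quad
d=\mathop{\rm dist}(k,S),\quad T(k)=t(1+|k-k_0|).
\]
Until Theorem 1 is proved, $C$ denotes absolute constants. Eigenvectors of $U_\pm$ are
\[
a_\pm=(1,-\zeta_\pm^*)^T,\qquad b_\pm=(\zeta_\pm,1)^T,\qquad \zeta_\pm=\frac{-ic_\pm}{k-B_\pm+\lambda_\pm}.
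\]
For $\delta\ge2$ we have $|\zeta_\pm|\le1/\delta$. The four unimodular matrices
$G_{\sigma\sigma'}=(a_\sigma,b_{\sigma'})/\sqrt{a_\sigma\wedge b_{\sigma'}}$ are therefore analytic there,
and equal to $I+O(1/\delta)$. We look for a matrix $\Psi(k;x,t)$, entire in $k$, such that
\be
M=\Psi G_{-+}\e^{i\theta\sigma_3}\quad(\Im k>0),\qquad M=\Psi G_{+-}\e^{i\theta\sigma_3}\quad(\Im k<0)
\label{M}
\ee
tends to $I$ at infinity.

This is a Riemann--Hilbert problem on a large circle and two real half-lines, of the type used in
\cite{BilM}. Because $G_{+-}^{-1}(k)=G_{-+}(\bar k)^\dagger$, the jump $J$ is positive definite on the
half-lines and satisfies $J(\bar k)^\dagger=J(k)$ on the circle. Such a problem is uniquely solvable
\cite[Thm.~9.3]{Zhou}. By uniqueness, $\det\Psi=1$ and $\Psi(\bar k)^\dagger=\Psi(k)^{-1}$, so
\emph{$\Psi$ is unitary for real $k$}. The jump is continuous in $(x,t)$ with values in
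$I+L^2\cap L^\infty$, so $\Psi$ is continuous up to $t=0$. Direct substitution shows that
$\Psi(k;x,0)=\e^{-iB_\pm x\sigma_3}\e^{xU_\pm}$ for $\pm x\ge0$.

For $t>0$, divide the plane into four sectors by the lines of slope $\pm1$ through $k_0$. Define
$\tilde M$ as in \eqref{M}, but with $G_{++}$ in the right sector and $G_{--}$ in the left one. Its
jumps on the four rays are triangular. Their diagonals are $1+O(k^{-2})$ and independent of $(x,t)$,
and their off-diagonal entries decay like Gaussians. Hence $\tilde M=I+M_1/k+o(1/k)$, and
$N=\tilde M\sigma_3\tilde M^{-1}$ has a complete expansion $\sigma_3+\sum_jN_jk^{-j}$, smooth in $(x,t)$.
The usual Liouville argument shows that $\Psi$ solves the Lax pair with $q=2i(M_1)_{12}$. Thus $q$ is a
smooth solution of Eq.~\eqref{nls}.

In the far field one has, with $C_\mu$ locally bounded in $\mu$,
\be
|q-q_\pm|\le C_\mu(t+\sqrt t)/|x|,\qquad \pm x\ge C_\mu t .
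\label{far}
\ee
To see this for $x>0$, move the center of the sectors to the stationary point $k_1\approx k_0$ of
$\theta_+=\lambda_+[x+2(k+B_+)t]$. Let $M_+$ be the matrix \eqref{M} of the pure wave $q_+$. Then
$\tilde MM_+^{-1}$ is analytic in the whole right sector, which contains the cuts. Up to a bounded
conjugation, its jumps on the rays have diagonal $1+O(k^{-2})$ and off-diagonal part
$O(|k_1|^{-1}\e^{-t|k-k_1|^2})$. They differ from $I$ by $O(1/|k_1|)$ in $L^\infty$ and by
$O((1+t^{-1/2})/|k_1|)$ in $L^1$. The Neumann series gives \eqref{far}.

Our starting point elsewhere is a crude exponential estimate.

\statement{Lemma 1}{For $\delta\ge3$,
\be
\log\|M\|\le C+Cy\sum_\pm\frac{T(B_\pm)}{|k-B_\pm|^2}\le C+C\,\frac{T(k)\,y}{\delta}.
\label{exp}
\ee
For $\delta\le3$, $\log\|\Psi\|\le C[1+T(B_+)+T(B_-)]$. For real $k$ with $\delta\ge4$,
$\|\Psi'(k)\|\le C[1+T(k)]$.}

\noindent\emph{Proof.} By symmetry, take $\Im k\ge0$. The functions $w_0=\log\|\Psi\|$ and
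$w_1=\log\|M\|$ are subharmonic. For $\delta\ge2$ they satisfy
\[
|w_0-w_1|<\gamma:=C+4ty\sqrt{1+(\Re k-k_0)^2}.
\]
Let $\chi$ be a cutoff with bounded derivatives, equal to 1 for $\delta\le2$ and to 0 for $\delta\ge3$.
Define $w=\max(w_0+(2\chi-1)\gamma,w_1)$ for $2<\delta<3$. Extend it by $w_0+\gamma$ inside and by $w_1$
outside. Then $\Delta w\ge-C\sum_\pm[1+T(B_\pm)]\mathbf 1_{|k-B_\pm|\le3}$, and $w\le C$ on $\mathbb R$ and
at infinity. The half-plane Green potential of each half-disk is at most $Cy/(1+|k-B_\pm|^2)$. The
maximum principle and $T(B_\pm)\le T(k)(1+|k-B_\pm|)$ give the first two claims.

Now let $k$ be real with $\delta\ge4$. On the unit half-disk about $k$ we have $w_0\le C(1+T)$, and
$w_0=0$ on its diameter. Hence $w_0(k+iy)\le C(1+T)y$. Since $i\Psi'\Psi^{-1}$ is Hermitian and
traceless at $k$, the derivative of $w_0(k+iy)$ at $y=0^+$ equals $\|\Psi'(k)\|$. \qed

\paragraph{A corrected Wronskian}
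Near a point outside $S$, let $\ell_1,\dots,\ell_4$ be continuations of $a_\pm,b_\pm$. They mark four
points $f\ell_j=0$ on the projective line of row vectors $f$. The double cover branched at these points
is a torus $\mathbb C/(\mathbb Z+\tau\mathbb Z)$, with $\tau(k)$ analytic. In a coordinate
$m=f\ell_j/f\ell_i$ the covering map is
\[
m=\mathcal P(z,k)=c(k)[\wp(z)-\wp(z_j)],
\]
where $z_j$ is a half-period.

For real constants $\alpha,\beta$, the curves $m=\mathcal P(\alpha+\beta\tau(k),k)$ form a foliation. It
does not depend on the choices made, and the four marked points are among its leaves. This is the
Betti foliation of arithmetic geometry \cite{CDMZ,UU}. Let $m'=X(m,k)$ be the equation of its leaves.

\statement{Lemma 2}{$|X(m,k)-X(\tilde m,k)|\le C|m-\tilde m|/d$, and $X(0,k)=0$. If $\tau(k)$ is taken in
the standard fundamental domain, then $|\tau'|\le C/d$.}

\noindent\emph{Proof.} Suppose that a zero-free analytic function on a disk of radius $d$ takes no value
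more than $p$ times. Then its logarithmic derivative at the center is at most $4p/d$
\cite[Ch.~5]{Hayman}. This applies to the coordinate $m_l$ of a third marked point and to the cross
ratios of the four points, since they are algebraic of bounded degree. One cross ratio is the modular
lambda function of $\tau$. Its logarithmic $\tau$-derivative is $i\pi\vartheta_4(0)^4$, which is bounded
away from zero for $\Im\tau\ge\sqrt3/2$. Thus $|\tau'|+|m_l'/m_l|\le C/d$.

Up to a factor depending only on $\tau$,
\[
\wp(z)-\wp(\tilde z)=\frac{\vartheta_1(z+\tilde z)\,\vartheta_1(z-\tilde z)}{\vartheta_1(z)^2\,\vartheta_1(\tilde z)^2}.
\]
For two distinct finite leaves, $(m-\tilde m)/m_l$ is therefore a ratio of values of $\vartheta_1$ at
non-lattice points $\alpha+\beta\tau$ with $|\beta|\le2$. By Jacobi's product formula, each value is an
exponential $\e^{i\beta''\tau}$ with $|\beta''|\le C$, times a constant, times factors
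$1-\e^{2\pi i(\alpha'+\beta'\tau)}$. Here $\alpha'$ is real, and $\beta'\ge0$ runs through finitely many
progressions of step one. The logarithmic $\tau$-derivative of a factor is at most
$2\pi\beta'/(\e^{2\pi\beta'\Im\tau}-1)$, and these bounds have a bounded sum. Hence
$|\partial_k\log(m-\tilde m)|\le C/d$. \qed

Fix a unit row vector $v$. Put $f=v\Psi$, $f_j=f\ell_j$ and $m=f_j/f_i$, and define
\be
\omega_v=\frac{f_i^2\,[m'-X(m,k)]}{\ell_i\wedge\ell_j}
=\frac{f_if_j'-f_jf_i'+O(|f_if_j|/d)}{\ell_i\wedge\ell_j}.
\label{omega}
\ee
This is the form $f\wedge df$ evaluated on the tangent vector $m'-X$, so it does not depend on the
coordinate. It is a single-valued, locally Lipschitz function on $\mathbb C\setminus S$. With
$(h_1,h_2)=vM$ and $n=h_1h_2$, Eq.~\eqref{omega} reads
\be
\omega_v=2i\theta'n+h_1h_2'-h_2h_1'+O(|n|/d).
\label{omega2}
\ee
The same formula holds with $\tilde M$ in place of $M$.

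\statement{Lemma 3}{For all $x$ and $t>0$ one has $P\omega_v=\e^{s}\,\Pi$. Here $\Pi$ is a polynomial of
degree at most seven, and $s$ is continuous on $\mathbb C\setminus S$ with
\be
|s(k)-s(\tilde k)|\le C\log\Big(1+\sqrt{|k-\tilde k|/\min(d(k),d(\tilde k))}\,\Big).
\label{s}
\ee}

\noindent\emph{Proof.} Let $F=f_1f_2f_3f_4$. If $F\equiv0$, then $m$ is a leaf and $\omega_v\equiv0$.
Otherwise, away from the zeros of $F$, write $m(k)=\mathcal P(z(k),k)$ with $z$ analytic. Then
\[
m'-X=\mathcal P_z\,\Theta,\qquad \Theta=z'-\tau'\,\frac{\Im z}{\Im\tau},\qquad
\bar\partial\Theta=-\frac{i\tau'}{2\Im\tau}\,\bar\Theta .
\]
The differential equation of $\wp$ gives $\omega_v=\sqrt{\tilde cF}\,\Theta$. The function $\tilde c(k)$
is analytic, nonzero and independent of $(x,t,v)$. Therefore
\be
\bar\partial\omega_v=-\frac{i\tau'}{2\Im\tau}\,\frac{\tilde cF}{|\tilde cF|}\,\bar\omega_v .
\label{vekua}
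\ee
By the Schwarz--Pick lemma on a disk, $\rho=|\tau'|/(2\Im\tau)\le1/d$. The same lemma on the universal
cover of a punctured disk gives $\rho=o(1/d)$ at each point of $S$ and at infinity.

We now use the similarity principle of Bers and Vekua \cite{Vekua}. Let
$\gamma=\bar\partial\omega_v/\omega_v$, with $\gamma=0$ where $\omega_v=0$. Fix $k_*\notin S$ and set
\[
s(k)=\frac1\pi\int_{\mathbb C}\Big(\frac1{k-w}-\frac1{k_*-w}\Big)\gamma(w)\,d^2w .
\]
Since $|\gamma(w)|\le\sum_{e\in S}|w-e|^{-1}$, rescaling $|k-\tilde k|$ to one gives \eqref{s}. Since
$\rho=o(1/d)$, we also have $s=o(|\log d|)$ at $S$ and at infinity. The function $\Pi=P\e^{-s}\omega_v$ is
analytic outside $S$.

At a point of $S$, at least two of the four lines remain distinct. Otherwise $U_\pm$ would be nilpotent
there with the same kernel, and the IC would have no jump. Using these two lines in \eqref{omega} gives
$\omega_v=O(1/d)$, so the singularities of $\Pi$ are removable. At infinity, \eqref{omega2} for
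$\tilde M$ gives $\omega_v=O(k)$, so $\deg\Pi\le7$. \qed

The constants in the last paragraph depend on $(x,t)$, but the degree of $\Pi$ and the bound \eqref{s}
do not. This is the source of all the uniformity below.

By Lemma 1 and \eqref{omega}, $|\omega_v|\le C(1+T)$ at real points with $\delta\ge4$ and $d\ge1$. On
the part of a disk of fixed radius where $d\ge1$, the ratio of any two values of $|\e^s/P|$ is bounded.
A polynomial of degree seven is controlled on that disk by its values on a unit interval inside it.
Hence, for every $R$,
\be
|\omega_v(k)|\le C(R)\,[1+T(k)]\qquad\text{if }\delta(k)\le R,\ d(k)\ge1 .
\label{omegabound}
\ee

\paragraph{The amplitude bound}
We first show that the term $2i\theta'n$ dominates \eqref{omega2} at a suitably weighted maximum of
$|n|$.

\statement{Lemma 4}{There is an absolute $R_1$ such that $|n|\le C$ for $\delta\ge R_1$ and all unit $v$.}

\noindent\emph{Proof.} By symmetry, take $\Im k\ge0$. Let $R_0$ be large. Choose
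$R\in\{R_0,20R_0,400R_0\}$ so that neither $\delta(k_0)$ nor $\delta(\kappa)$ lies in $[R/4,4R]$. Let
$\chi$ be a cutoff equal to 1 for $\delta\le R$ and to 0 for $\delta\ge2R$, with
$|\nabla^j\chi|\le CR^{-j}$. Put
\[
\varphi=K\chi\,|\theta'|\,y/R .
\]
By \eqref{exp}, an absolute $K$ makes $\log|n|\le C+\varphi$ for $R/2\le\delta\le R$. Also,
$|\Delta\varphi|\le C|\theta'|/R^2$ for $\delta\ge R/2$. Here and below, $C$ is independent of $R_0$.

Consider the supremum of $\log|n|-\varphi$ over $\delta\ge R/2$. This function is at most $C$ on the real
axis, at infinity and for $\delta\le R$, and it is subharmonic for $\delta>2R$. So either the supremum is
at most $C$, or it is attained at a point $w_0$ with $R\le\delta\le2R$. In the second case we may
assume, by \eqref{exp}, that
\[
|n(w_0)|\ge1,\qquad \Lambda y_0\ge R,\qquad\text{where }\Lambda=|\theta'(w_0)|,\quad y_0=\Im w_0\le2R .
\]

Work in the disk of radius $r=y_0/16$ about $w_0$, where $|\theta'|$ is comparable to $\Lambda$. Let
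$\nu(\sigma)$ count the zeros $w_l$ of $n$ within distance $\sigma$ of $w_0$. Jensen's formula and
maximality give
\[
\int_0^\sigma\frac{\nu(\sigma')}{\sigma'}\,d\sigma'
\le\frac1{2\pi}\int_0^{2\pi}\varphi(w_0+\sigma\e^{i\alpha})\,d\alpha-\varphi(w_0)
\le\frac{C\Lambda\sigma^2}{R^2}.
\]
Thus $\nu(\sigma)\le C\Lambda\sigma^2/R^2$ for $\sigma\le r/2$, and the sum of $|w_l-w_0|^{-1}$ over these
zeros is at most $C\Lambda/R$.

By \eqref{exp}, $\log|h_j|\le H=C\Lambda y_0/R$ in the disk. Since $|n(w_0)|\ge1$, also
$\log|h_j(w_0)|\ge-H$. The circular means of $|\log|h_j||$ are therefore at most $3H$. The zeros of $h_j$
are zeros of $n$, so the differentiated Poisson--Jensen formula gives
\[
|h_j'/h_j|(w_0)\le\sum_l|w_l-w_0|^{-1}+CH/r\le C\Lambda/R .
\]
Moreover $d(w_0)\ge R/2$ and $\Lambda\ge1/2$. If $R_0$ is a large enough absolute constant,
\eqref{omega2} yields $|\omega_v(w_0)|\ge\Lambda|n(w_0)|$. But \eqref{omegabound} gives
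$|\omega_v(w_0)|\le C(R_0)\Lambda$. Hence the supremum is bounded by an absolute constant. Since
$\varphi=0$ for $\delta\ge2R$, the lemma follows. \qed

\noindent\emph{Proof of Theorem 1.} Put
$n_{\sigma\sigma'}=(fa_\sigma)(fb_{\sigma'})/(a_\sigma\wedge b_{\sigma'})$. Thus $n=n_{-+}$ above the real
axis and $n=n_{+-}$ below it. The linear relation among three vectors in $\mathbb C^2$ gives
\be
\begin{aligned}
n_{-+}-n_{++}&=r_+^*(fb_+)^2,&\qquad n_{++}-n_{+-}&=r_+(fa_+)^2,\\
n_{-+}-n_{--}&=r_-(fa_-)^2,& n_{--}-n_{+-}&=r_-^*(fb_-)^2,
\end{aligned}
\label{jumps}
\ee
where $r_\pm=(\zeta_+-\zeta_-)/[(a_\pm\wedge b_+)(a_\pm\wedge b_-)]$.

Let $\mathcal K$ be the union of the disks of radius $R_1$ about $B_+$, $B_-$ and $k_0$. Enlarge $R_1$ so
that $\|M\|\le C\e^{Ty/2}$ outside $\mathcal K$. Take $v=(1,0)$. The integral of $n$ over a large circle
tends to $\pi q$, so
\be
\pi q=\oint_{\partial\mathcal K}n\,dk-\sum_\pm\int_{k\in\mathbb R\setminus\mathcal K,\ \pm(k-k_0)>0}
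\big[r_\pm(fa_\pm)^2+r_\pm^*(fb_\pm)^2\big]\,dk .
\label{trace}
\ee
The first term is bounded by Lemma 4.

The set $\mathbb R\setminus\mathcal K$ has at most four components. On each one, deform each term to the
two legs of the right isosceles triangle on that interval, or to a ray of slope $\pm1$ if the interval is
unbounded. Move $fb_+$ and $fa_-$ upward, and $fa_+$ and $fb_-$ downward. In these half planes $fa$ and
$fb$ equal $M_{11}\e^{-i\theta}$ and $M_{12}\e^{i\theta}$, up to factors $1+O(\delta^{-2})$. On the new
contours the exponentials decay, and $|\Im\theta|\ge2Ty$. Each integrand is then at most
\be
C\delta^{-1}\|M\|^2\e^{-2|\Im\theta|}\le C\delta^{-1}\e^{-3Ty}.
\label{decay}
\ee
Since $T\ge ty$, this proves \eqref{bound} for $t\ge1$.

For $t<1$ we subtract the linear term. By \eqref{exp}, $M$ is bounded outside the disks of radii
$R_\pm=3+T(B_\pm)$ about $B_\pm$. Its jump across $\mathbb R$ is $O(1/\delta)$, which is bounded in $L^2$.
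Cauchy's formula gives
\[
\|M-I\|\le C\|M\|\Big(y^{-1/2}+\sum_\pm\frac{R_\pm}{|k-B_\pm|}\Big)
\le C\|M\|\Big(y^{-1/2}+t+\frac{1+T}{\delta}\Big),
\]
the first inequality being trivial where $|k-B_\pm|\le2R_\pm$. Recall that $\delta\ge\max(1,y)$. Replacing
$M$ by $I$ on the deformed contours therefore costs at most
\[
C\int\Big(y^{-1/2}+t+\frac{1+T}\delta\Big)\frac{\e^{-3Ty}}{\delta}\,dy\le C .
\]
Up to a bounded error, what remains is
\[
\int_{\mathbb R\setminus\mathcal K}\Big(\frac{c_+}{k-B_+}-\frac{c_-}{k-B_-}\Big)\frac{\e^{-2i\theta}}{2i}\,dk .
\]
For a real polynomial $p$, the integrals $\int_{r<|k|<r'}\e^{ip(k)}dk/k$ are bounded in terms of $\deg p$
alone \cite{SW}. Removing two more intervals of length $2R_1$ changes each term by at most $C$. This
proves \eqref{bound} for all $t>0$.

Finally, $q$ is bounded, $\Psi_x=U\Psi$, and $\Psi$ is continuous up to $t=0$. Hence $q(\cdot,t)$ tends
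weakly to the IC as $t\to0$. By \eqref{far}, $q-q_\pm$ is bounded in $L^2(\mathbb R_\pm)$ on bounded time
intervals. The difference of two solutions in this class lies in $L^2$, and it vanishes by Duhamel's
formula and Gronwall's inequality. \qed

\paragraph{Finite-gap structure}
We next prove Theorem 2(a). The case $\xi=\pm\infty$ follows from \eqref{far}, so let $\xi$ be finite. We
drop the index $n$ and pass to subsequences freely. Normalize $P$ so that its largest coefficient has
modulus one, and let $S$ now denote the zero set of its limit. Estimates in $k$ are locally uniform
outside $S$, where we choose the $\ell_j$ to converge to nonzero vectors. For a traceless matrix $Z$ we
write $Z[v]=v\wedge vZ$. This quadratic form determines $Z$.

\emph{Step 1: compactness.} In each of the four sectors $N[v]=-2n_{\sigma\sigma'}$. By Lemma 4,
\eqref{jumps} and \eqref{decay}, $N$ is bounded outside a fixed disk, and its jumps there are
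$O(\e^{-ct|k|^2})$ with $c>0$. By Cauchy's formula, every coefficient $N_j$ is bounded. The equation
$N_x=[U,N]$ expresses all $x$-derivatives of $q$ as polynomials in the $N_j$. Hence the translates of $q$
converge smoothly to a solution $\tilde q$. Likewise $N\to N_\infty$, which is analytic near $k=\infty$
and equals $\sigma_3$ there.

\emph{Step 2: a differential equation in $k$.} We claim that there is a traceless matrix $\mathcal A(k)$
such that, with $\psi_j=\Psi\ell_j$,
\be
\omega_v=\mathcal A[v]+O(1)\quad\text{for all unit }v,\qquad \psi_j'=\mathcal A\psi_j+O(|\psi_j|).
\label{ode}
\ee
Fix $k$, and let $\ell_*$ be a unit vector with $|\Psi\ell_*|=1/\|\Psi\|$. Apply Lemma 2 to the two
eigenlines of $U_+$, in both orders. It shows that $X$ is a bounded Lipschitz field on the sphere,
uniformly along the sequence. A traceless matrix $\mathcal B$ induces a M\"obius field on the sphere
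through $f'=-f\mathcal B$. By the Lipschitz bound, we can choose a bounded $\mathcal B_j$ whose field
agrees with $X$ at the two points $f\ell_*=0$ and $f\ell_j=0$.

Set $\mathcal A_j=(\Psi'+\Psi\mathcal B_j)\Psi^{-1}$, so that $\mathcal A_j[v]=f\wedge(f'+f\mathcal B_j)$.
The two fields differ at $f$ by $O(|f\ell_*|/|f|)$. Hence
\[
|\omega_v-\mathcal A_j[v]|\le C|f|\,|f\ell_*|\le C .
\]
In particular, the four matrices $\mathcal A_j$ differ by $O(1)$. The point $f\ell_j=0$ moves along a leaf,
so $\ell_j'-\mathcal B_j\ell_j$ is a bounded multiple of $\ell_j$. This proves \eqref{ode} with
$\mathcal A=\mathcal A_1$.

By Lemma 3 and \eqref{omegabound}, the functions $\omega_v/t$ are locally bounded and equicontinuous.
So $\mathcal A/t$ converges locally uniformly to a \emph{continuous} matrix $L(k)$ on
$\mathbb C\setminus S$. It is anti-Hermitian for real $k$, where $\mathcal A=\Psi'\Psi^{-1}+O(1)$.

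\emph{Step 3: growth rates.} By Lemma 1 and \eqref{ode}, the functions $t^{-1}\log|\psi_j|$ converge
uniformly to Lipschitz subharmonic functions $u_j$. The mean over $v$ of $\log(|\psi_j|/|v\psi_j|)\ge0$
is a constant. So for almost every $v$ we also have $t^{-1}\log|f_j|\to u_j$ in $L^1_{\rm loc}$.
Convergent subharmonic functions have gradients that converge in $L^1_{\rm loc}$
\cite[Thm.~3.2.13]{Hor}. Hence $f_j'/(tf_j)\to2\partial u_j$ in $L^1_{\rm loc}$. Using two such vectors $v$
and \eqref{ode}, we get
\be
(L-2\partial u_j)\,\psi_j/|\psi_j|\to0\ \text{ in measure},\qquad (2\partial u_j)^2=-\det L\ \text{ a.e.}
\label{eig}
\ee

For large $k$ in the upper half plane, Lemma 4 shows that the product of the norms of the two columns
of $M$ lies between 1 and $C$. Their exponential growth rates are thus opposite subharmonic functions,
and so they are harmonic. By \eqref{exp} they are $O(y/|k|^2)$. By reflection, the functions $u_j$ for
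$a_-$ and $b_+$ are $\Im g$ and $-\Im g$, where $g=2k^2+\xi k+O(1/k)$ has real coefficients. Since
$\Psi a_-$ and $\Psi b_+$ are the eigenvectors of $N$ in the upper sector, \eqref{eig} gives there
\be
L=-ig'N_\infty .
\label{LN}
\ee

\emph{Step 4: $L$ is analytic.} Suppose first that the limiting IC has no jump. Then the four lines merge
in pairs, so $\Im\tau\to\infty$, while $\tau'$ is bounded by Lemma 2. Thus $\bar\partial L=0$ by
\eqref{vekua}.

Otherwise the four lines stay distinct. Put $u=\lim t^{-1}\log\|\Psi\|$. Then
\be
u=\max(u_i,u_j),\qquad u_i+u_j\ge0\qquad(i\ne j),
\label{max}
\ee
the inequality because $\psi_i\wedge\psi_j=\ell_i\wedge\ell_j$. So at each point at least three of the
$u_j$ equal $u$. Lipschitz functions have equal gradients almost everywhere on the set where they agree.
With \eqref{eig}, this shows that $\partial\sum_ju_j$ equals $2\partial u$ or $4\partial u$ almost
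everywhere. In particular it is nonzero almost everywhere on the open set $\{\det L\ne0\}$. Now
\[
\frac1t\,\bar\partial\frac F{|F|}=-\frac12\,\frac F{|F|}\,\overline{\Big(\frac{F'}{tF}\Big)} .
\]
The left side tends to zero in distributions, and $F'/(tF)\to2\partial\sum_ju_j$ in $L^1_{\rm loc}$.
Therefore $F/|F|$ tends weakly to zero on $\{\det L\neq0\}$, and \eqref{vekua} shows that $L$ is analytic
on that set.

By Rad\'o's theorem, a continuous function that is analytic where it is nonzero is analytic
everywhere. So $\det L$ is analytic on $\mathbb C\setminus S$. Its zeros are isolated by \eqref{LN}, and
they are removable singularities of $L$.

\emph{Step 5: $L$ is rational.} In the limit Lemma 3 gives $PL[v]=\e^s\Pi$, with $s$ still obeying
\eqref{s}. If $\Pi\not\equiv0$, then $s$ is single-valued and analytic on $\mathbb C\setminus S$, with at
most logarithmic growth at $S$ and at infinity. So $s$ is constant, and $PL$ is a polynomial.

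Let $Y(k;x',t')$ be the solution of the Lax pair of $\tilde q$ with $Y(k;0,0)=I$. It is entire in $k$. The
matrix $YLY^{-1}$ solves the differential equations in \eqref{fg} and has the same poles as $L$. By
\eqref{LN}, it equals $-ig'N_\infty(k;x',t')$ near infinity. It is thus rational, with leading term
$-4ik\sigma_3$. This proves Theorem 2(a). \qed

\paragraph{The spectral curve}
We now prove Theorem 2(b). Let $Q=\det L=-(2\partial u)^2$. A bounded nonnegative subharmonic function has
a locally square-integrable gradient. So $Q$ is locally integrable, its poles are simple, and $u$ extends
continuously to $S$. There are no real poles, because $Q\ge0$ on $\mathbb R$.

\emph{Admissibility.} Away from $S$ and the zeros of $Q$, use $\int\sqrt Q\,dk$ as a local coordinate, and
let $p$ be its imaginary part. By \eqref{eig}, $\nabla u_j=\pm\nabla p$ almost everywhere. So $u_j$ is a
function of $p$ alone, and it is convex with slopes $\pm1$.

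We claim that $u+\min_ju_j$ is also convex in $p$. This is clear where a single index attains the
minimum. Where two indices attain it, all four $u_j$ agree by \eqref{max}. Each one-sided slope of
$u+\min_ju_j$ is then the sum of the largest and the smallest slope of the $u_j$ on that side. This sum
does not decrease from left to right, which proves the claim.

Thus $u+\min_ju_j$ is a bounded nonnegative function, subharmonic off a finite set. It vanishes near
infinity by Step 3. Therefore
\be
\min_ju_j=-u\qquad\text{everywhere.}
\label{min}
\ee
On $\{u>0\}$ exactly one line has $u_j=-u$, by \eqref{max}. We call it the recessive line. It is locally
constant as a label, and $u$ is harmonic there, since $u$ and $-u$ are both subharmonic. This gives (i).
The recessive lines on the two sides of an arc of $\{u=0\}$ are different, since $-|p|$ is not convex.

By the maximum principle every component of $\{u>0\}$ is unbounded. In the upper half plane there are
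only two such regions near infinity, with recessive lines $b_+$ and $a_-$. Continuation cannot turn an
eigenline of $U_+$ into one of $U_-$, so the two regions lie in different components. This gives (ii).
The eigenvalue of the recessive line gives (iii).

Exactly one arc of $\{u=0\}$ ends at a simple pole of $Q$. The recessive line must therefore be branched
at that pole, which is then one of $E_\pm,\bar E_\pm$. Hence $Q$ is admissible.

\emph{Uniqueness.} Consider the metric tree made of four half-lines joined at their origin, labelled by
the two branches of $\lambda_+$ and the two branches of $\lambda_-$. An admissible $Q$ assigns to $k$ the
point at distance $u(k)$ on the half-line selected by (iii). Off a finite set this is locally a harmonic
function with values in one geodesic of the tree.

The distance between points on two geodesics is a convex function of their coordinates. So the distance
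between the points assigned by two admissible functions is subharmonic in the upper half plane. It
vanishes on $\mathbb R$ and, by (i), at infinity. It is therefore zero, and the two functions coincide.
Conditions (i)--(iii) do not involve $\phi$.

\emph{Genus.} The polynomial $\lambda_+^2\lambda_-^2Q$ has degree six. If $Q$ had no real zero, $u$ would
be positive just above the whole real axis, and $D_+$ would equal $D_-$. So $Q$ has a real zero, which has
even order. This leaves at most four zeros and four poles of odd order, so the genus is at most three.

\emph{Poles of $L$.} Let $e\in S$ with $u(e)>0$, say $e\in D_+$. Then $\Psi U_+\Psi^{-1}/\lambda_+$ is
analytic in a fixed disk about $e$. Its eigenvectors are two of the $\psi_j$, with harmonic growth rates
$u$ and $-u$. Take a small circle about $e$ on which $Q\ne0$.

On this circle the direction of each $\psi_j$ converges uniformly to the eigenline of $L$ with eigenvalue
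$2\partial u_j$. Indeed, start from a point where it stays away from that eigenline, and move along a short
segment in the direction of $-\nabla u_j$. Along it the other eigenvalue is expanding. By \eqref{ode},
$|\psi_j|$ would grow exponentially, although $u_j$ decreases.

Hence $\Psi U_+\Psi^{-1}/\lambda_+$ converges uniformly on the circle to $\pm L/\sqrt Q$. Since
$\sqrt Q=\pm2i\partial u$ is analytic at $e$, so is $L$. This completes the proof of Theorem 2. \qed

Condition (i) is the link with modulation theory. It says that $dg$ has real periods on $w^2=Q_\xi$. So
$dg=\xi\,d\Omega_1+d\Omega_2$, where $d\Omega_1$ and $d\Omega_2$ are the real-normalized quasi-momentum and
quasi-energy differentials. This combination vanishes at every movable branch point, which is the
self-similar form of the Whitham equations \cite{FL,Bikbaev}. Conditions (ii) and (iii) select the solution
of this elliptic system that the NLS dynamics produces.

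\paragraph{Inward counter-propagating flows}
As an illustration, take $A_\pm=1$, $\phi=0$ and $\mu=2B>0$, and consider the central zone $x=o(t)$. The
function $g=2\lambda_+\lambda_--2(1-B^2)$ gives
\be
Q_0=\frac{16k^2(k^2+1-B^2)^2}{\lambda_+^2\lambda_-^2},\qquad
\lambda_+^2\lambda_-^2=(k^2+1-B^2)^2+4B^2,
\ee
which is the genus-1 curve found on the $t$-axis in \cite{BLS1}. The set $\Im g=0$ consists of the two axes
and of four arcs of $\Re k^2=B^2-1$, which join $E_\pm,\bar E_\pm$ to the axes. Each $D_\pm$ is a quadrant
slit from $E_\pm$, so $Q_0$ is admissible. Here $P$ is a constant multiple of $\lambda_+^2\lambda_-^2$.

For $\mu\ge2$ all zeros of $Q_0$ are real. Since $\|L\|^2=Q_0$ on $\mathbb R$, the matrix $PL$ is divisible by
$k(k^2+1-B^2)$, and the quotient is quadratic in $k$. So every limit in the zone $x=o(t)$ is an elliptic
wave with branch points $E_\pm,\bar E_\pm$. This includes the critical collision $\mu=2$, where $Q_0$ has a
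zero of order six.

For $\mu<2$ the same curve acquires double points at $\pm i\sqrt{1-B^2}$. This is the transition studied in
\cite{BLS3}. Theorem 2 identifies the spectral curve of every limit in the whole zone, without the
spectral assumption made there.

\paragraph{Discussion}
We have shown that no Riemann problem for the focusing NLS equation amplifies its data by more than a
universal factor. We have also shown that the description by modulated finite-gap waves proposed in
\cite{B2018} holds uniformly on the whole line, provided that genus three and degenerate solutions are
allowed. Theorem 1 is not asymptotic, and it applies equally to $\epsilon=1$, the value used in the
simulations of \cite{B2018}.

The tools have separate origins. The form $\Theta\,dk$, and the use of its index to bound tangencies with
the Betti foliation, are due to Ulmer and Urz\'ua \cite{UU} (see also \cite{CDMZ}), who considered algebraic
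sections of elliptic surfaces. The argument for \eqref{min} is modeled on the potential-theoretic approach
to value distribution of Eremenko and Sodin \cite{ES}. What is new here is to apply the first idea to the
transcendental functions $v\Psi$, and to combine it with unitarity on the real axis. This replaces the local
parametrices whose degeneration has confined earlier estimates to individual sectors.

The results have limits. We have not computed the best value of $C_0$. Theorem 2 gives neither a rate of
convergence nor the phases of the finite-gap solution, both of which are provided in
\cite{BKS,BM,BV,BLS2,BLS3} for the regions treated there. The function $Q_\xi$ is characterized uniquely, but
we have not listed the values of $\xi$ at which its genus changes. Finally, the proof uses the fact that a
single jump involves exactly four eigenlines, so data with several jumps will need a further idea.

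\end{document}
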